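\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\Dr}{\operatorname{Dr}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Steady motion of a body through a BGK gas]{Steady motion of a solid body through a BGK gas under an arbitrary force}
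\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stationary BGK model outside a convex solid body which reflects the gas diffusely and is pulled by a constant force. For every force and every Knudsen number, we prove that there are a terminal velocity and a stationary flow whose drag balances the force and which tends to the corresponding Maxwellian at infinity. The main difficulty is to bound the parameters of the local Maxwellian from above and below, since nothing is small and no inflow is prescribed. We derive from the endpoint multilinear Kakeya inequality a Sobolev type estimate, which shows that the local Maxwellian is close to the far field outside a set of finite measure. The particles emitted from the complement of this set then replace the inflow data of the slab theory.
\end{abstract}
\maketitle

\section{Introduction}
The BGK model \cite{BGK} replaces the collision integral of the Boltzmann equation by a relaxation toward the local Maxwellian, and it is a standard tool for computing rarefied flows around bodies. A basic question about such flows is that of the terminal velocity. A solid body is pulled by a constant force through a gas which is at rest far away. Is there a state in which the body moves with constant velocity and the gas, seen from the body, is stationary?

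For a viscous incompressible fluid the answer is positive for data of any size. Leray \cite{Leray} constructed stationary flows past an obstacle, and Weinberger \cite{Wein} and Serre \cite{Serre1} solved the problem of steady fall. For a gas without collisions the stationary state is explicit, and the approach to it is studied in \cite{CMP,ACMP,CS,BCM}. For a gas with collisions the theory begins with Ukai and Asano \cite{UA1,UA2}, who treated slowly moving bodies. As far as we know, all published existence results for a collisional flow past a reflecting body are perturbations of an equilibrium. In this work we answer the question for the BGK model with no restriction on the force or on the Knudsen number.

Section 2 describes the model and Section 3 states the result. In Section 4 we estimate the macroscopic parameters and the terminal velocity for a damped equation, uniformly in the damping. Section 5 writes the damped problem as a fixed point problem. Sections 6 and 7 show that the solution map preserves the solution space and is continuous. The damping is removed in Section 8.

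\section{BGK model for a gas around a moving body}
We work in the frame of the body, in units for which the density and the temperature at infinity are equal to one.\medskip

\noindent$\bullet$ {\bf Geometry:} The body $\cO\subset\R^3$ is bounded, open and convex, with $C^1$ boundary. The gas fills $\Omega=\R^3\setminus\overline{\cO}$, and $n(x)$ is the unit normal pointing into $\cO$. We set
\[
\Gamma_\pm=\{(x,v)\in\partial\Omega\times\R^3:\ \pm v\cdot n(x)>0\},\qquad \Gamma=\Gamma_+\cup\Gamma_-,\qquad d\gamma=|v\cdot n|\,dS\,dv .
\]
Particles hit the body on $\Gamma_+$ and leave it on $\Gamma_-$. For $v\ne0$, almost every line parallel to $v$ either lies in $\Omega$ or meets $\overline\Omega$ in two half-lines. We call these lines and half-lines \emph{rays}. Every ray is unbounded. On the rays issued from $\Gamma_\pm$ we have $dx\,dv=dt\,d\gamma$. The backward exit time is $t_-(x,v)=\inf\{t>0:x-tv\in\overline\cO\}$, so that $t_-=\infty$ on $\Gamma_+$.\medskip

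\noindent$\bullet$ {\bf Macroscopic fields:} For a velocity distribution function $f(x,v)\ge0$ we define
\[
\rho=\int f\,dv,\qquad \rho u=\int vf\,dv,\qquad 3\rho T=\int|v-u|^2f\,dv,\qquad
\cM(f)=\frac{\rho}{(2\pi T)^{3/2}}\,e^{-\frac{|v-u|^2}{2T}} .
\]

\noindent$\bullet$ {\bf Far field:} If the body moves with velocity $-U$, the gas at infinity is described by
\[
\mu_U(v)=(2\pi)^{-3/2}e^{-|v-U|^2/2}.
\]

\noindent$\bullet$ {\bf Wall:} The body is impermeable and has the temperature of the far field. The flux of incident particles and the diffusely reflected distribution are
\[
j(x)=\int_{v\cdot n>0}f\;v\cdot n\,dv,\qquad \cR f(x,v)=\sqrt{2\pi}\,j(x)\,\mu_0(v).
\]

\noindent$\bullet$ {\bf Drag:} The force exerted by the gas on the body is
\[
\Dr(f)=\int_{\partial\Omega}\int_{\R^3}v\,(v\cdot n)\,f\,dv\,dS .
\]

Let $\tau>0$ be the Knudsen number and let $-\bF\in\R^3$ be the applied force. The body is not allowed to rotate; see Corollary \ref{free} for the case in which no torque is needed to ensure this. The problem is to find $f$ \emph{and} $U$ such that
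\begin{equation}\label{BGK}
v\cdot\nabla_xf=\frac1\tau\big(\cM(f)-f\big)\ \text{ on }\Omega\times\R^3,\qquad f=\cR f\ \text{ on }\Gamma_-,
\end{equation}
and
\[
f\to\mu_U\ \text{ as }|x|\to\infty,\qquad \Dr(f)=\bF .
\]

\section{Main result}
We first fix the notation.\medskip

\noindent$\bullet$ We write $\Omega_r=\Omega\cap\{|x|<r\}$, $\jb v=(1+|v|^2)^{1/2}$ and $\|f\|_{L^1_2}=\int|f|\jb v^2dv$. The symbol $\iint$ denotes the integral over $\Omega\times\R^3$, and $\iint_A$ the integral over $A\times\R^3$.

\noindent$\bullet$ For $a,b\geq0$ we set
\[
h(a|b)=a\log\frac ab-a+b,\qquad d(a,b)=(a-b)\log\frac ab=h(a|b)+h(b|a).
\]

\noindent$\bullet$ For $\kappa>0$ and a source $S\ge0$ we set $\cT_\kappa S(x,v)=\int_0^{t_-}e^{-\kappa t}S(x-tv,v)\,dt$. For $g\ge0$ on $\Gamma_-$, Fubini's theorem gives
\begin{equation}\label{fub}
\kappa\iint\cT_\kappa S+\int_{\Gamma_+}\cT_\kappa S\,d\gamma=\iint S,\qquad
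\kappa\iint e^{-\kappa t_-}g(x-t_-v,v)=\int_{\Gamma_-}g\,d\gamma .
\end{equation}

\noindent$\bullet$ The solution $f=\cL_\kappa S$ of $v\cdot\nabla_xf+\kappa f=S$ with diffuse reflection is defined by $f=\cT_\kappa S$ on $\Gamma_+$, $f=\cR f$ on $\Gamma_-$, and
\[
f(x,v)=e^{-\kappa t_-}\cR f(x-t_-v,v)+\cT_\kappa S(x,v)\quad\text{on }\Omega\times\R^3 .
\]
The first term is zero when $t_-=\infty$.

\begin{definition}
A measurable function $f\ge0$ is a mild solution of \eqref{BGK} if $0<\|f(x,\cdot)\|_{L^1_2}<\infty$ for almost every $x\in\Omega$, $f=\cL_{1/\tau}(\cM(f)/\tau)$ almost everywhere, and the boundary values given by this formula satisfy $\int_\Gamma\jb v^2f\,d\gamma<\infty$.
\end{definition}

\begin{theorem}\label{main}
For every $\tau>0$ and every $\bF\in\R^3$ there exist $U\in\R^3$ and a mild solution $f$ of \eqref{BGK} such that $\Dr(f)=\bF$ and
\begin{equation}\label{far}
\int_\Omega\min\big\{1,\|f(x,\cdot)-\mu_U\|_{L^1_2}\big\}^6dx<\infty .
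\end{equation}
This solution has the following further properties.

\noindent$(1)$ The density is bounded below by a positive constant, and for every $r>0$
\[
\iint_{\Omega_r}\big(|v|^{2/3}+|v|^3\big)f+\int_{\Omega_r}\frac{dx}T<\infty .
\]
$(2)$ Mass, momentum and energy are conserved: for $\phi\in C^1_c(\R^3)$ and $\psi\in\{1,v_1,v_2,v_3,|v|^2\}$,
\[
\iint\psi f\,v\cdot\nabla\phi=\int_{\partial\Omega}\phi\int_{\R^3}\psi f\,v\cdot n\,dv\,dS .
\]
$(3)$ The entropy production is at most the power of the applied force:
\[
\frac1\tau\iint d(f,\cM(f))\le U\cdot\bF .
\]
Moreover $U\cdot\bF>0$ if $\bF\neq0$.
\end{theorem}

\begin{corollary}\label{free}
Let $\bF\neq0$ and suppose that $\cO$ is symmetric with respect to two distinct planes containing the line $\R\bF$. Then the solution can be chosen so that $U$ is a positive multiple of $\bF$ and the torque $\int_{\partial\Omega}\int(x\times v)(v\cdot n)f\,dv\,dS$ vanishes.
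\end{corollary}

Thus a ball, a convex body of revolution pulled along its axis, and an ellipsoid pulled along a principal axis all admit a steady free motion, however large the force is.

\begin{remark}
The velocity $U$ is an unknown of the problem. We do not prove that every value of $U$ occurs; this would require a bound on the drag in terms of $U$. We also do not prove uniqueness, or local integrability of $\rho$ itself. All the fluxes in (2) are locally integrable by (1).
\end{remark}

Our argument resembles in part the method used by Kim, Lee and Yun \cite{KLY} for reactive BGK models in a slab, which develops that of \cite{BY}. The nonlinearity enters the mild form through finitely many equilibrium parameters, so the task is to bound these from above and below. The lower bound on the temperature comes from the particles that arrive without collision from a place where the distribution is known. In \cite{KLY} that place is the boundary, and most particles survive because $\tau$ is large. Here $\tau$ is arbitrary and the wall only returns what it receives.

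In our proof that place lies inside the gas. Let $W(x)\in[0,1]$ measure the distance from $\cM(f)$ to $\mu_U$, and let $\cD$ be the entropy production. We prove that
\[
\int_\Omega W^6dx\le C\cD
\]
without any prior bound on $\rho$, $u$ or $T$ (Lemma \ref{L6}). So the set $B$ on which $W$ is not small has finite measure, and from any point most rays spend a definite time outside $B$. This bounds the flux at the wall (Lemma \ref{wall}) and the temperature from below (Lemma \ref{cold}). It also shows that a fast body produces entropy at its surface at a rate at least of order $|U|^3$. The available power is at most $|\bF||U|$, so $U$ is bounded (Proposition \ref{speed}).

We close this section with the related analytical results. Stationary solutions of the BGK model in a slab were constructed by Ukai \cite{Ukai}. For the Boltzmann equation with large data, Arkeryd and Nouri treated the slab \cite{AN1}, and bounded domains with a kernel truncated at small velocities \cite{AN2}. The idea of playing a lower bound on $f$ against the entropy production is theirs. The exterior problem near equilibrium is studied in \cite{UA1,UA2,UYZ}, and its hydrodynamic limit in \cite{EGM,GJ}. See also \cite{CDL} for a free boundary problem for the Boltzmann equation.

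Several of our tools are borrowed. The use of the prescribed force to bound the dissipation follows the fluid theory \cite{Wein,Serre1}, and \eqref{far} is modelled on the $L^6$ decay of Leray's solutions. The entropy production at the wall is that of Darroz\`es and Guiraud \cite{DG}. The compactness argument of Section 7 and the use of multipliers to gain a velocity moment go back to Perthame \cite{P}. The link between the multilinear Kakeya inequality and kinetic transport is noted in \cite{BBGL}. Related determinant inequalities for fields with controlled divergence appear in \cite{Serre2,DP}.

\section{Estimates of the macroscopic parameters}
The change of variables $x\mapsto x/\tau$ only changes $\cO$ and $\bF$, so from now on $\tau=1$. Given $U$, we write $\mu=\mu_U$, $M=\cM(f)$ and
\[
\cH(f)=\iint h(f|\mu),\qquad \cH_\pm(f)=\int_{\Gamma_\pm}h(f|\mu)\,d\gamma,\qquad \cI(f)=\int_{\Gamma_+}h(f|\cR f)\,d\gamma .
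\]
For $0<\eps\le1$ we put $\kappa=1+\eps$ and
\[
\mathsf d=d(f,M)+\eps\,d(f,\mu),\qquad D(x)=\int\mathsf d\,dv,\qquad\cD=\int_\Omega D\,dx .
\]
In this section $(f,U)$ is assumed to have the following three properties.\medskip

$(\mathcal A)$ $f=\cL_\kappa(M+\eps\mu)$.

$(\mathcal B)$ $\cH(f)<\infty$ and $\cH_+(f)\le\cH_-(f)<\infty$.

$(\mathcal C)$ $\cD+\cI(f)\le U\cdot\bF$.\medskip

\noindent By $(\mathcal A)$, the function $f$ is locally absolutely continuous on almost every ray, and
\begin{equation}\label{eq}
v\cdot\nabla_xf=M-f+\eps(\mu-f).
\end{equation}
The positive constants $C$ and $c$ depend only on $\cO$ and $|\bF|$. In particular they do not depend on $\eps$ or $U$.

\subsection{Auxiliary inequalities}
We use the elementary inequalities
\begin{equation}\label{el}
4(\sqrt a-\sqrt b)^2\le d(a,b),\qquad|a-b|\le\sqrt{a\,d(a,b)}+d(a,b),\qquad a\le Kb+\frac{2\,d(a,b)}{\log K}\quad(K\ge2).
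\end{equation}
Since $\log(M/\mu)$ is a linear combination of $1$, $v$ and $|v|^2$, we also have
\begin{equation}\label{pyth}
\int h(f|\mu)\,dv=\int h(f|M)\,dv+\int h(M|\mu)\,dv .
\end{equation}
For a polynomial $p$, let $\|p\|$ be the Euclidean norm of its coefficients. Fix a degree, a bounded set $Z\subset\R^N$ and $\lambda>0$. Then there is $c>0$ such that
\begin{equation}\label{poly}
|\{z\in Z:|p(z)|<c\|p\|\}|\le\lambda
\end{equation}
for all $p$ of at most that degree. This follows from the compactness of $\{\|p\|=1\}$, because the zero set of a nonzero polynomial is null.

For $\psi(x,v)\ge0$ we define
\[
\Delta[\psi](x)=\iiint|\det(v^1,v^2,v^3)|\,\psi(x,v^1)\psi(x,v^2)\psi(x,v^3)\,dv^1dv^2dv^3 .
\]

\begin{lemma}\label{det}
Suppose that $\psi(x,\cdot)\ge a$ on a subset of $\{|v-v_0|\le r\}$ of measure at least $r^3$. Then $\Delta[\psi](x)\ge c\,a^3r^{11}(|v_0|+r)$.
\end{lemma}
\begin{proof}
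With $v^i=v_0+rz^i$ the determinant becomes
\[
r^2\,v_0\cdot(z^1\times z^2+z^2\times z^3+z^3\times z^1)+r^3\det(z^1,z^2,z^3).
\]
This polynomial has norm at least $cr^2(|v_0|+r)$. Apply \eqref{poly} with $\lambda=1/2$.
\end{proof}

We need the endpoint multilinear Kakeya inequality of Guth \cite{Guth}, in the affine invariant form of \cite{BG}. We quote it from \cite[Theorem 1 and the footnote following it]{CV}. Let $\pi_e$ be the orthogonal projection onto $e^\perp$. For every measurable $g(e,y)\geq0$, where $e\in\mathbb S^2$ and $y\in e^\perp$,
\begin{equation}\label{kak}
\int_{\R^3}\bigg(\int_{(\mathbb S^2)^3}|\det(e^1,e^2,e^3)|\prod_{i=1}^3g(e^i,\pi_{e^i}x)\,de^1de^2de^3\bigg)^{1/2}dx\le C\bigg(\int_{\mathbb S^2}\int_{e^\perp}g\,dy\,de\bigg)^{3/2}.
\end{equation}

\begin{lemma}\label{sob}
Let $\psi\ge0$ be integrable on $\Omega\times\R^3$ and locally absolutely continuous on almost every ray. Then
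\[
\int_\Omega\Delta[\psi]^{1/2}dx\le C\Big(\iint|v\cdot\nabla_x\psi|\Big)^{3/2}.
\]
\end{lemma}
\begin{proof}
Almost every ray is an unbounded interval on which $\psi$ is integrable. Hence
\[
\psi(x,v)\le\Psi(x,v):=\int_\R\big(1_\Omega|v\cdot\nabla_x\psi|\big)(x+tv,v)\,dt .
\]
The function $\Psi$ is constant along lines. Take $g(e,y)=\int_0^\infty r^3\Psi(y,re)\,dr$ in \eqref{kak}. The left-hand side becomes $\int\Delta[\Psi]^{1/2}dx$, and
\[
\int_{\mathbb S^2}\int_{e^\perp}g\,dy\,de=\int|v|\int_{v^\perp}\Psi\,dy\,dv=\iint|v\cdot\nabla_x\psi| .\qedhere
\]
\end{proof}

\subsection{Distance from the far field}
The function $q_x(z)=\log\big(M(x,U+z)/\mu(U+z)\big)$ is a polynomial of degree at most two in $z$. We define
\[
W(x)=\min\{1,\|q_x\|\}.
\]

\begin{lemma}\label{L6}
We have $\int_\Omega W^6dx\le C\cD$.
\end{lemma}
\begin{proof}
In this proof $v$ ranges over the ball $|v-U|\le1$, where $c\le\mu\le1$. Put
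\[
w=\min\{1,|\log(f/\mu)|\},\qquad w_M=\min\{1,|\log(M/\mu)|\}.
\]
The map $a\mapsto\min\{1,|\log(a/\mu)|\}$ is a Lipschitz function of $\sqrt a$. Hence
\begin{equation}\label{ww}
|w-w_M|^2\le C\,d(f,M),\qquad w^2\le Ch(f|\mu),\qquad w_M^2\le Ch(M|\mu).
\end{equation}
We have $w_M\le CW$, and \eqref{poly} gives $w_M\ge cW$ outside a set of velocities of measure at most $1$. By \eqref{ww}, \eqref{pyth} and $(\mathcal B)$, the number $X=\int W^6dx$ is therefore finite.

Let $\psi=w^41_{|v-U|\le1}$, which is integrable by \eqref{ww}. Its derivative vanishes almost everywhere on $\{w=1\}$, and $c\le f\le C$ on $\{w<1\}$. So \eqref{eq} and \eqref{el} give
\[
|v\cdot\nabla_x\psi|\le C\big(w^3\sqrt{\mathsf d}+\mathsf d\big).
\]
Since $w^6\le C(W^6+\mathsf d)$ by \eqref{ww}, we obtain $\iint|v\cdot\nabla_x\psi|\le C(\sqrt{X\cD}+\cD)$.

Suppose that $D(x)\le\eta W(x)^2$, where $\eta$ is a small constant. By \eqref{ww} and Chebyshev's inequality, $w\ge cW$ on a set of velocities of measure at least $1$. Lemma \ref{det} then gives $\Delta[\psi](x)\ge c\jb UW^{12}$. At all other points $W^6\le D/\eta$. Hence Lemma \ref{sob} yields
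\[
X\le C\cD+C\jb U^{-1/2}\big(\sqrt{X\cD}+\cD\big)^{3/2}.
\]
By $(\mathcal C)$ we have $\cD\le|\bF|\jb U$. Thus $X\le C\cD+CX^{3/4}\cD^{1/4}$, and the claim follows.
\end{proof}

Fix an absolute constant $\delta_0\in(0,1)$ so small that $\|q\|\le\delta_0$ implies $|q(z)|\le1+|z|^2/4$. We define
\[
B=\{x\in\Omega:W(x)>\delta_0\}.
\]
By Lemma \ref{L6} and $(\mathcal C)$,
\begin{equation}\label{good}
|B|\le C|U|,\qquad\text{and}\qquad c\,e^{-|v-U|^2}\le M(x,v)\le e^{-|v-U|^2/4}\quad\text{for }x\in\Omega\setminus B .
\end{equation}

\begin{lemma}\label{rays}
Let $x,v_0\in\R^3$ and $L\ge1$, and fix a sign $\pm$. Suppose that $L^3\ge C_*|B|/\jb{v_0}$, where $C_*$ is a suitable absolute constant. Then for all $v$ in the ball $|v-v_0|\le1$, except a set of measure at most $1$,
\[
|\{t\in[L,2L]:x\pm tv\notin B\}|\ge L/2 .
\]
\end{lemma}
\begin{proof}
For fixed $y$, the times $t\in[L,2L]$ with $|\pm(y-x)/t-v_0|\le1$ lie in an interval of length at most $CL/\jb{v_0}$. The change of variables $y=x\pm tv$ therefore gives
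\[
\int_{|v-v_0|\le1}\int_L^{2L}1_B(x\pm tv)\,dt\,dv\le\frac{C|B|}{\jb{v_0}L^2}.
\]
Now use Chebyshev's inequality.
\end{proof}

\subsection{Wall flux and terminal velocity}
\begin{lemma}\label{wall}
We have $\int_{\partial\Omega}j\log_+j\,dS\le C\exp\big(C\jb U^{1/3}\big)$.
\end{lemma}
\begin{proof}
For $y\in\partial\Omega$ apply Lemma \ref{rays} with $v_0=-2n(y)$, the sign $+$, and $L=C\jb U^{1/3}$. The velocities in this ball satisfy $v\cdot n\le-1$ and $|v|\le3$. We obtain a set of pairs $(t,v)$, of measure at least $1/2$, for which $y+tv\in\Omega\setminus B$ and, by $(\mathcal A)$,
\[
f(y+tv,v)\ge\theta j(y),\qquad\theta=ce^{-4L}<1 .
\]
Outside $B$ we have $M\le1$, so that $d(f,M)\ge\frac12f\log f$ whenever $f\ge2$. Since $dx\,dv=dt\,d\gamma$, it follows that
\[
\int_{\{\theta j\ge2\}}\theta j\log(\theta j)\,dS\le C\cD .
\]
If $j\ge4\theta^{-2}$, then $\theta j\geq2$ and $\log(\theta j)\ge\frac12\log j$. Hence $\int j\log_+j\,dS\le C\theta^{-3}+C\theta^{-1}\cD$, and we conclude by $(\mathcal C)$.
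\end{proof}

\begin{proposition}\label{speed}
There is a constant $U_0$, depending only on $\cO$ and $|\bF|$, such that $|U|\le U_0$.
\end{proposition}
\begin{proof}
We may assume $|U|\ge4$. Let $\Sigma=\{x\in\partial\Omega:n\cdot U\ge|U|/2\}$. The normal is uniformly continuous and takes every value in $\mathbb S^2$, so $\Sigma$ has area at least $c$.

Let $x\in\Sigma$ and $|v-U|\le1$. Then $v\cdot n\ge|U|/4$, and in particular $t_-=\infty$. By \eqref{good} we can apply Lemma \ref{rays} with $v_0=U$, the sign $-$, and $L=C$ independent of $U$. Together with $(\mathcal A)$ and \eqref{good}, this shows that
\[
f(x,v)\ge\int_L^{2L}e^{-2t}M(x-tv,v)\,dt\ge c
\]
on a set of such velocities of measure at least $1$. On this set $\cR f\le j\,e^{-|U|^2/4}$. Since $h(a|b)\ge\max\{0,a(\log(a/b)-1)\}$, we get
\[
\int_{v\cdot n>0}h(f|\cR f)\,v\cdot n\,dv\ge c|U|\Big(\frac{|U|^2}4-\log_+j(x)-C\Big).
\]
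By Jensen's inequality and Lemma \ref{wall},
\[
\int_{\partial\Omega}\log_+j\,dS\le C\log\Big(2+\int_{\partial\Omega} j\,dS\Big)\le C|U|^{1/3}.
\]
Integrating over $\Sigma$ and using $(\mathcal C)$, we find
\[
|\bF||U|\ge\cI(f)\ge c|U|^3-C|U|^{4/3},
\]
which bounds $|U|$.
\end{proof}

Lemma \ref{wall} now bounds $\cH_-(f)$. With $(\mathcal B)$, $(\mathcal C)$ and \eqref{good} we arrive at
\begin{equation}\label{basic}
|U|+\cD+|B|+\cH_+(f)+\cH_-(f)\le C .
\end{equation}

\subsection{Density and temperature}
We introduce
\[
s=(|u|^2+3T)^{1/2},\qquad\sigma=\min\{1,s\}^{1/3},\qquad\omega(v)=\min\{1,|v|\}^{1/3},\qquad\Lambda=\max_vM=\frac\rho{(2\pi T)^{3/2}} .
\]
Then $\int|v|^2f\,dv=\int|v|^2M\,dv=\rho s^2$. By Jensen's inequality, $\int\omega^2f\,dv$ and $\int\omega^2M\,dv$ are at most $\rho\sigma^2$. Outside $B$ the quantities $\rho$, $s$, $1/T$ and $\Lambda$ are bounded by $C$, so we only have to estimate them on $B$.

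\begin{lemma}\label{cold}
For almost every $x\in\Omega$ we have $\rho\ge c$ and $1/T\le C(1+D+\rho\sigma^2)$.
\end{lemma}
\begin{proof}
By convexity, $t_-(x,v)=\infty$ for all $v$ in a half-space, and half of the unit ball has measure larger than $2$. Apply Lemma \ref{rays} with $v_0=0$, the sign $-$, and $L=C$. As in the preceding proof, we find $c_0>0$ such that $f(x,\cdot)\ge c_0$ on a subset of the unit ball of measure at least $1$. In particular $\rho\ge c_0$.

On a part of this set of measure at least $1/2$ we have $|v-u|\ge1/3$. There
\[
d(f,M)\ge\frac{c_0}2\log\frac{c_0}{2M}\ge\frac{c_0}2\Big(\frac1{18T}+\frac32\log T-\log\rho-C\Big).
\]
Hence $1/T\le C(1+D+\log_+\rho)$. Finally, $\sigma^2\ge\min\{1,T\}^{1/3}$ gives $\log_+\rho\le\rho\sigma^2+\frac13\log_+(1/T)$, and the last term is absorbed by the left-hand side.
\end{proof}

For the upper bounds we study the part of $f$ which lies above a wide Gaussian:
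\[
m(v)=8e^{-|v-U|^2/8},\qquad E=(f-m)_+ .
\]
If $a>m(v)$ and $b\le e^{-|v-U|^2/4}$, then $\log(a/b)\ge2+|v-U|^2/8$, and so
\begin{equation}\label{thr}
\jb v^2a\le C\,h(a|b)\le C\,d(a,b).
\end{equation}
This applies to $b=\mu$ everywhere and to $b=M$ outside $B$. In particular $\iint\jb v^2E$ and $\int_B\rho(1+s^2)\,dx$ are finite, although we have no uniform bound for them.

\begin{lemma}\label{excess}
We have $v\cdot\nabla_xE=1_B(M-f)+R$, where
\[
\iint\jb v^2|R|+\iint_{\Omega\setminus B}\jb v^2E+\iint_B\jb v^2(f-E)+\int_\Gamma\jb v^2f\,d\gamma\le C .
\]
\end{lemma}
\begin{proof}
By \eqref{eq},
\[
R=\eps1_{f>m}(\mu-f)+1_{\Omega\setminus B}1_{f>m}(M-f)-1_B1_{f\le m}(M-f).
\]
By \eqref{thr}, the first two terms and $1_{\Omega\setminus B}E$ are at most $C\jb v^{-2}\mathsf d$ in absolute value. In the third term, either $M\le16e^{-|v-U|^2/16}$, and then $|M-f|$ obeys the same bound, or $\log(M/f)\ge\log2+|v-U|^2/16$, and then $\jb v^2|M-f|\le C\mathsf d$. Next, $0\le f-E\le m$. On $\Gamma$ we have $\jb v^2f\le\jb v^2m+Ch(f|\mu)$. All the claims now follow from \eqref{basic}.
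\end{proof}

\begin{lemma}\label{mass}
We have $\int_B\big(\rho\sigma^2+T^{-1}+\Lambda^{1/3}\big)\,dx\le C$.
\end{lemma}
\begin{proof}
Let $Y=\int_B\rho\sigma^2dx<\infty$. Lemma \ref{cold} gives $\int_BT^{-1}dx\le C(1+Y)$. By Lemma \ref{excess} and \eqref{el},
\[
\iint\omega|v\cdot\nabla_xE|\le C+\Big(\cD\iint_B\omega^2M\Big)^{1/2}+\cD\le C(1+Y)^{1/2}.
\]
Let $N=\{x\in B:1+D\le\eta\rho\}$, where $\eta$ is a small constant. The set $B\setminus N$ contributes at most $C$ to $Y$. For $x\in N$ we have
\[
\int|E-M|\,dv\le\int m\,dv+\sqrt{\rho D}+D\le C\sqrt\eta\,\rho .
\]
On the ball $|v-u|\le\sqrt T$ we have $M\ge c\rho T^{-3/2}$. So for small $\eta$ the inequality $E\ge M/2$ holds on this ball outside a set of measure $T^{3/2}$. The inequality $|v|\ge cs$ also holds there outside a set of measure $T^{3/2}$. Thus $\omega E\ge c\sigma\rho T^{-3/2}$ on a subset of the ball of measure at least $T^{3/2}$, and Lemma \ref{det} gives
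\[
\Delta[\omega E]\ge c(\rho\sigma)^3Ts\ge c(\rho\sigma^2)^3T\quad\text{on }N .
\]
By H\"older's inequality and Lemma \ref{sob},
\[
\int_N\rho\sigma^2dx\le C\Big(\int_\Omega\Delta[\omega E]^{1/2}dx\Big)^{2/3}\Big(\int_B\frac{dx}T\Big)^{1/3}\le C(1+Y)^{5/6}.
\]
Hence $Y\le C$. The bound on $\Lambda$ follows from $\Lambda\le\rho\sigma^2\max\{1,T^{-1}\}^{11/6}\le(1+\rho\sigma^2+T^{-1})^3$.
\end{proof}

\begin{lemma}\label{hot}
We have $\int_B\rho T\,dx\le C$.
\end{lemma}
\begin{proof}
Let $T_0\ge1$ be a constant to be chosen. Where $T\le T_0$ we have $\rho T\le T_0\rho\sigma^2$, and Lemma \ref{mass} applies. It remains to bound
\[
\mathcal E=\iint_Z|v|^2M<\infty,\qquad Z=B\cap\{T>T_0\}.
\]
By Lemma \ref{excess}, $v\cdot\nabla_xE+E=1_BM+R'$ with $\iint\jb v^2|R'|\le C$. Since $E\ge0$, integration along rays gives
\[
\cT_1(1_ZM)\le E+\cT_1|R'|\quad\text{on }\Omega\times\R^3\text{ and on }\Gamma_+ .
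\]
We apply \eqref{fub} to $|v|^21_ZM$, and use this inequality on $(\Omega\setminus B)\times\R^3$ and on $\Gamma_+$. With Lemma \ref{excess} we obtain
\[
\mathcal E\le C+\iint_B|v|^2\cT_1(1_ZM)\le C+\int_Z\int_0^\infty\int|v|^2M(y,v)1_B(y+tv)\,dv\,dt\,dy .
\]
Since $|v|^2M\le C\rho s^2T^{-3/2}$, the inner integral is at most $\rho s^2\min\{1,C|B|T^{-3/2}t^{-3}\}$. Its integral in $t$ is at most $C\rho s^2T^{-1/2}$. Therefore $\mathcal E\le C+CT_0^{-1/2}\mathcal E$, and we choose $T_0$ large.
\end{proof}

\begin{lemma}\label{third}
For $r\ge1$ we have
\[
\iint_{\Omega_r}|v|^2E\le Cr^{2/3},\qquad\iint_{\Omega_r}\big(|v|^{2/3}+|v|^3\big)f+\int_{\Omega_r}\rho(s+s^2)\,dx\le Cr^3 .
\]
\end{lemma}
\begin{proof}
Let $\zeta(t)=\max\{-r,\min\{t,r\}\}$. We multiply the equation of Lemma \ref{excess} by $\zeta(x_i)v_i\jb v$ and integrate along rays. This is legitimate because $\jb v^2E$ and $\jb v^2v\cdot\nabla_xE$ are integrable. We get
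\[
\iint_{\Omega\cap\{|x_i|<r\}}v_i^2\jb vE\le Cr+r\int_B\Big|\int v_i\jb v(M-f)\,dv\Big|\,dx .
\]
The function $v_i\jb v$ has a bounded Hessian, and $M-f$ is orthogonal to affine functions of $v$. A Taylor expansion at $u$ thus bounds the last integrand by $C\rho T$. By Lemma \ref{hot} and summation over $i$,
\[
\iint_{\Omega_r}|v|^3E\le Cr .
\]
Lemmas \ref{excess} and \ref{mass} give $\iint\omega^2E\le C$. The first claim now follows from $|v|^2\le r^{2/3}\omega^2+r^{-1/3}|v|^3$. The second follows from $f\le m+E$, $|v|^{2/3}+|v|^2\le2(\omega^2+|v|^3)$, $s\le\sigma^2+s^2$ and Lemma \ref{mass}.
\end{proof}

The estimates so far would still allow the flow to concentrate in thin jets. The energy of a jet grows linearly with its length, so the sublinear bound in Lemma \ref{third} rules this out.

\begin{lemma}\label{ui}
For every $r\ge1$ and $\delta>0$ there is $K$, depending only on $r$, $\delta$, $\cO$ and $|\bF|$, such that $\iint_{\Omega_r}|v|^2(f-K)_+\le\delta$.
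\end{lemma}
\begin{proof}
Let $K\ge8$, $V=\sqrt{\log K}$ and $E_K=(f-K)_+\le E$. For $\ell\ge r$ take
\[
\xi(x)=\frac{x}{\sqrt{r^2+|x|^2}}\,\chi(x/\ell),
\]
where $\chi$ is smooth, $0\le\chi\le1$, $\chi=1$ on the unit ball and $\chi=0$ outside the ball of radius $2$. The gradient of the first factor is positive definite, and it is at least $c/r$ times the identity on $\Omega_r$. We test the equation for $E_K$ with $\xi\cdot v$. This gives
\[
\frac cr\iint_{\Omega_r}|v|^2E_K\le\frac C\ell\iint_{\Omega_{2\ell}}|v|^2E+\int_\Gamma|v|E_K\,d\gamma+\eps\iint|v|f1_{f>K}+\int_{\Omega_{2\ell}}|S_K|\,dx,
\]
where
\[
S_K=\int_{\{f>K\}}v(M-f)\,dv=-\int_{\{f\le K\}}v(M-f)\,dv .
\]
The first term on the right is at most $C\ell^{-1/3}$ by Lemma \ref{third}. On $\{f>K\}$ we have $\log(f/\mu)-1\ge c\jb vV$. So the second and third terms are at most $C/V$ by \eqref{basic}.

In either formula for $S_K$, the velocities $|v|>V$ contribute at most $2\rho s^2/V$. For $|v|\le V$ we use $|M-f|=d(f,M)/|\log(f/M)|$ in two cases.

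If $\Lambda\le\sqrt K$, then $|M-f|\le2\mathsf d/V^2$ on $\{f>K\}$, and the first formula gives
\[
|S_K|\le2(\rho s^2+D)/V .
\]
If $\Lambda\ge K^9$, we use the second formula. On $\{f\le K\}$ either $M\le K^2$ or $|M-f|\le\mathsf d/V^2$. Hence
\[
|S_K|\le2(\rho s^2+D)/V+CV^4K^2 .
\]
By Lemma \ref{mass} this second case occurs on a set of measure at most $CK^{-3}$. On the remaining set $A_K=\{\sqrt K<\Lambda<K^9\}$ we only use $|S_K|\le2\rho s$. Altogether,
\[
\frac cr\iint_{\Omega_r}|v|^2E_K\le C\ell^{-1/3}+\frac{C\ell^3}{\sqrt{\log K}}+2\int_{A_K\cap\Omega_{2\ell}}\rho s\,dx .
\]
Now let $K_1\geq 8$ and $K_{i+1}=K_i^{18}$. The sets $A_{K_1},\dots,A_{K_J}$ are disjoint. By Lemma \ref{third}, the last integral is at most $C\ell^3/J$ for one of them. Since $E_{K_J}\le E_{K_i}$ for all $i\le J$,
\[
\frac cr\iint_{\Omega_r}|v|^2E_{K_J}\le C\ell^{-1/3}+\frac{C\ell^3}{\sqrt{\log K_1}}+\frac{C\ell^3}J .
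\]
We choose first $\ell$ large, and then $K_1$ and $J$.
\end{proof}

\section{Fixed point set-up}
We now construct pairs with the properties $(\mathcal A)$, $(\mathcal B)$ and $(\mathcal C)$. In Sections 5--7 the number $\eps\in(0,1]$ is fixed, and constants may depend on it. Let $U_1=U_0+1$, with $U_0$ from Proposition \ref{speed}. For a number $L_\eps$ to be chosen, our solution space is
\[
\cK=\Big\{(g,U):\ g\ge0,\quad\iint h(g|\mu_0)\le L_\eps,\quad|U|\le U_1\Big\}.
\]
We give it the weak topology of $L^1(\Omega\times\R^3,e^{-|x|}dx\,dv)\times\R^3$. The set $\cK$ is convex and closed. The entropy bound makes it equi-integrable and tight, so it is compact by the Dunford--Pettis theorem. It is metrizable because the space is separable.

For $(g,U)\in\cK$ we put
\begin{equation}\label{lin}
G(x,v)=g(x,v-U),\qquad f=\cL_\kappa(G+\eps\mu_U).
\end{equation}
The solution map is $\Phi(g,U)=(g',U')$, where
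\[
g'(x,v)=\cM(f)(x,v+U),\qquad U'=\Pi\big(U+\bF-\Dr(f)\big),
\]
and $\Pi$ is the nearest point projection onto the ball $\{|U|\le U_1\}$. The hypotheses of the Schauder--Tychonoff theorem are verified in Propositions \ref{into} and \ref{cont}.

\section{$\Phi$ maps $\cK$ into itself}
\begin{proposition}\label{into}
If $L_\eps$ is large enough, then $\Phi$ is well defined and $\Phi(\cK)\subset\cK$. Moreover, the function $f$ in \eqref{lin} satisfies $\cH(f)\le L_\eps$ and $\cH_+(f)\le L_\eps$.
\end{proposition}

We begin with the entropy balance at the wall.

\begin{lemma}\label{dg}
Suppose that $\cH_+(f)<\infty$ and $f=\cR f$ on $\Gamma_-$. Then $\cH_-(f)<\infty$ and
\[
\cH_-(f)-\cH_+(f)=U\cdot\Dr(f)-\cI(f).
\]
\end{lemma}
\begin{proof}
Finiteness of $\cH_+(f)$ implies that $(\jb v^2+|\log f|)f$ is integrable on $\Gamma_+$. By Jensen's inequality $j\log_+j$ is integrable on $\partial\Omega$. Hence $\cH_-(f)<\infty$, and all the integrals below converge. We write
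\[
h(f|\mu_U)=f\log\frac f{\mu_0}-(U\cdot v)f+\Big(\frac{|U|^2}2-1\Big)f+\mu_U,
\]
multiply by $v\cdot n$ and integrate over $\partial\Omega\times\R^3$. The left-hand side gives $\cH_+(f)-\cH_-(f)$. The third term gives zero because $\int f\,v\cdot n\,dv=0$, and the fourth gives $\int U\cdot n\,dS=0$. The second gives $-U\cdot\Dr(f)$. For the first, at each point of the wall,
\[
\int f\log\frac f{\mu_0}\,v\cdot n\,dv=\int_{v\cdot n>0}f\log\frac f{\mu_0}\,v\cdot n\,dv-j\log(\sqrt{2\pi}\,j)=\int_{v\cdot n>0}h(f|\cR f)\,v\cdot n\,dv .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{into}]
Formula \eqref{lin} expresses $f$ as a convex combination of values of $\cR f$, $G$ and $\mu$. By Jensen's inequality,
\[
h(f|\mu)\le e^{-\kappa t_-}h(\cR f|\mu)(x-t_-v,v)+\cT_\kappa h(G|\mu)
\]
on $\Omega\times\R^3$, and also on $\Gamma_+$, where the first term is absent. With \eqref{fub} we obtain
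\[
\cH_+(f)\le L_\eps,\qquad\kappa\cH(f)+\cH_+(f)\le L_\eps+\cH_-(f).
\]
Lemma \ref{dg} then gives $\kappa\cH(f)\le L_\eps+U_1|\Dr(f)|$. By Young's inequality $ab\le h(a|\mu)+\mu(e^b-1)$, with $b$ a large multiple of $\jb v$,
\[
U_1|\Dr(f)|\le C\int_{\Gamma_+}\jb vf\,d\gamma\le\frac\eps2\cH_+(f)+C_\eps,
\]
where $C_\eps$ does not depend on $L_\eps$. So $\cH(f)\le L_\eps$ if $L_\eps\ge2C_\eps/\eps$. In particular $f(x,\cdot)\in L^1_2$ for almost every $x$. Since $f>0$, the Maxwellian $\cM(f)$ is well defined. Finally, \eqref{pyth} gives $\iint h(g'|\mu_0)=\cH(\cM(f))\le L_\eps$.
\end{proof}

\section{$\Phi$ is continuous in $\cK$}
We use the velocity averaging lemma \cite{GLPS} in the following form. If $(f_k)$ and $(v\cdot\nabla_xf_k)$ are weakly relatively compact in $L^1_{\rm loc}(\Omega\times\R^3)$, then $(\int f_k\phi\,dv)$ is relatively compact in $L^1_{\rm loc}(\Omega)$ for every $\phi\in C_c(\R^3)$.

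Let $\mathcal P=\overline\Omega\times(\R^3\setminus\{0\})$. Weak convergence in $L^1_{\rm loc}(\mathcal P)$ means weak convergence in $L^1$ of every compact subset of $\mathcal P$.

\begin{lemma}\label{stab}
Let $\kappa_k\to\kappa$ in $[1,2]$, and let $0\le S_k\to S$ weakly in $L^1_{\rm loc}(\mathcal P)$. Put $f_k=\cL_{\kappa_k}S_k$ and $f=\cL_\kappa S$. Suppose that
\[
\iint_{\Omega_r}|v|^2S_k\le Cr^3\quad(r\ge1),\qquad\int_{\Gamma_+}\big(\jb v^2+\log_+f_k\big)f_k\,d\gamma\le C .
\]
Then $f_k\to f$ weakly in $L^1_{\rm loc}(\mathcal P)$ and weakly in $L^1(\Gamma,\jb v\,d\gamma)$. In particular $\Dr(f_k)\to\Dr(f)$.
\end{lemma}
\begin{proof}
Let $\phi$ be a bounded function on $\Omega\times\R^3$ or on $\Gamma_+$, supported in a compact subset of $\mathcal P$. By Fubini's theorem, the integral of $\phi\,\cT_{\kappa_k}S_k$ equals $\iint\phi_k^*S_k$. Here $\phi^*_k$ is obtained by following $\phi$ forward along rays with the weight $e^{-\kappa_kt}$. The functions $\phi_k^*$ converge uniformly, vanish for $v$ outside a compact subset of $\R^3\setminus\{0\}$, and satisfy $|\phi_k^*|\le Ce^{-c|x|}$. By the first hypothesis, these integrals converge to the integral of $\phi\,\cT_\kappa S$.

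The second hypothesis makes the values on $\Gamma_+$ weakly relatively compact in $L^1(\jb v\,d\gamma)$, so they converge weakly in this space. Hence $j_k\to j$ weakly in $L^1(\partial\Omega)$. This gives the convergence on $\Gamma_-$, and that of the terms $e^{-\kappa_kt_-}\cR f_k(x-t_-v,v)$.
\end{proof}

\begin{proposition}\label{cont}
The map $\Phi:\cK\to\cK$ is continuous.
\end{proposition}
\begin{proof}
Let $(g_k,U_k)\to(g,U)$ in $\cK$, and define $G_k$, $f_k$ by \eqref{lin}. The sequence $(G_k)$ is locally equi-integrable, and testing with continuous functions shows that it converges to $G$ weakly in $L^1_{\rm loc}$. Let $m_k=8e^{-|v-U_k|^2/8}$. By \eqref{thr},
\[
\iint\jb v^2(G_k-m_k)_+\le C .
\]
With Proposition \ref{into}, this shows that Lemma \ref{stab} applies. Thus $f_k\to f$ weakly in $L^1_{\rm loc}(\mathcal P)$ and $\Dr(f_k)\to\Dr(f)$, so that $U_k'\to U'$.

We have
\[
f_k\le2m_k+\cT_\kappa(G_k-m_k)_++e^{-\kappa t_-}\cR f_k(x-t_-v,v).
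\]
A particle with velocity $v$ spends a time at most $2r/|v|$ in $\Omega_r$. Hence $\iint_{\Omega_r}|v|^3f_k$ is bounded for each $r$. The entropy bounds make $(f_k)$ and $v\cdot\nabla_xf_k=G_k+\eps\mu_{U_k}-\kappa f_k$ weakly relatively compact in $L^1_{\rm loc}$. By the averaging lemma and the bound on the third moment, the mass, momentum and energy densities of $f_k$ converge to those of $f$ in $L^1_{\rm loc}(\Omega)$.

The limit $f$ has positive density and temperature almost everywhere. So every subsequence has a further subsequence along which $g'_k\to g'$ almost everywhere. Since $\cK$ is compact, $g_k'\to g'$ weakly.
\end{proof}

\begin{proposition}\label{approx}
For every $\eps\in(0,1]$ there is a pair $(f,U)$ which satisfies $(\mathcal A)$, $(\mathcal B)$, $(\mathcal C)$ and $\Dr(f)=\bF$.
\end{proposition}
\begin{proof}
By the Schauder--Tychonoff theorem, $\Phi$ has a fixed point. For this point $G=\cM(f)=M$, which is $(\mathcal A)$. By \eqref{eq}, along almost every ray,
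\[
v\cdot\nabla_xh(f|\mu)+h(f|\mu)+h(M|f)+\eps\,d(f,\mu)=h(M|\mu).
\]
The functions $h(f|\mu)$ and $h(M|\mu)$ are integrable, and the other two undifferentiated terms are non-negative. In particular $h(f|\mu)$ tends to zero along a sequence at each infinite end of almost every ray. We integrate along the rays and use \eqref{pyth}. The result is $\cD=\cH_-(f)-\cH_+(f)$, which gives $(\mathcal B)$. By Lemma \ref{dg},
\[
\cD+\cI(f)=U\cdot\Dr(f).
\]
The equation $U=\Pi(U+\bF-\Dr(f))$ means that $\bF-\Dr(f)=\lambda U$ with $\lambda\ge0$, and that $\lambda=0$ unless $|U|=U_1$. Hence $U\cdot\Dr(f)\le U\cdot\bF$, which is $(\mathcal C)$. Proposition \ref{speed} now shows that $|U|\le U_0<U_1$. Therefore $\lambda=0$.
\end{proof}

\section{Removal of the damping}
\begin{proof}[Proof of Theorem \ref{main}]
Let $\eps_k\to0$ and let $(f_k,U_k)$ be given by Proposition \ref{approx}. The estimates of Section 4 hold uniformly in $k$. We pass to subsequences without further mention, and we assume that $U_k\to U$.\medskip

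\noindent(1) \emph{Convergence of the macroscopic fields.} By Lemmas \ref{third} and \ref{ui}, the sequence $(f_k)$ is bounded and equi-integrable on compact subsets of $\mathcal P$. So is $(M_k)$, because $M_k\le Kf_k+2\mathsf d_k/\log K$ for all $K\ge2$. Let $f$ be the weak limit of $f_k$ in $L^1_{\rm loc}(\mathcal P)$. By the averaging lemma,
\[
\int f_k\phi\,dv\to\int f\phi\,dv\quad\text{in }L^1_{\rm loc}(\Omega)\qquad\text{for }\phi\in C_c(\R^3\setminus\{0\}).
\]
The bound on $(|v|^{2/3}+|v|^3)f_k$ in Lemma \ref{third} extends this to $\phi=v_i$, to $\phi=|v|^2$, and to bounded continuous $\phi$ vanishing near $0$.

For the density we must also control the slow particles. By \eqref{el},
\[
\int_{|v|<\delta}f_k\,dv\le C\delta^3K\Lambda_k+\frac{2D_k}{\log K}.
\]
Both $\Lambda_k^{1/3}$ and $D_k$ are bounded in $L^1(\Omega_r)$. Choosing first $K$ and then $\delta$, we see that the left-hand side tends to zero in measure on $\Omega_r$ as $\delta\to0$, uniformly in $k$. It follows that $\rho=\int f\,dv$ is finite almost everywhere and that $\rho_k\to\rho$ locally in measure.

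By Lemma \ref{cold}, $\rho\ge c$. The temperature of $f$ is positive because $f(x,\cdot)$ is a nonzero function in $L^1_2$. Hence $(\rho_k,u_k,T_k)\to(\rho,u,T)$ almost everywhere. Consequently $M_k\to M=\cM(f)$ almost everywhere and in $L^1_{\rm loc}(\mathcal P)$.\medskip

\noindent(2) \emph{The equation and the drag.} By \eqref{basic} and Lemma \ref{third}, Lemma \ref{stab} applies to $S_k=M_k+\eps_k\mu_{U_k}$. It gives $f=\cL_1M$ and $\Dr(f)=\lim\Dr(f_k)=\bF$. The bound on the boundary values and property (1) of the theorem follow from Lemmas \ref{excess}, \ref{mass} and \ref{third} by lower semicontinuity.\medskip

\noindent(3) \emph{The far field.} Since $d$ is convex, $(\mathcal C)$ gives $\iint d(f,M)\le U\cdot\bF$. Define $W$ from $M$ and $\mu=\mu_U$ as before, and put $D=\int d(f,M)\,dv$. By Lemma \ref{L6} and Fatou's lemma,
\begin{equation}\label{last}
\int_\Omega W^6dx\le C\,U\cdot\bF .
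\end{equation}
At a point where $W\le\delta_0$ we have $\|M-\mu\|_{L^1_2}\le CW$. There we also have $\|f-M\|_{L^1_2}\le C(\sqrt D+D)$. Indeed, $|f-M|\le\sqrt{m\,d(f,M)}$ on $\{f\le m\}$ by the first inequality in \eqref{el}, and \eqref{thr} applies on $\{f>m\}$. Thus, at almost every point of $\Omega$,
\[
\min\{1,\|f-\mu\|_{L^1_2}\}^6\le C(W^6+D),
\]
which proves \eqref{far}.

If $U\cdot\bF=0$, then $f=M$, and $M=\mu$ by \eqref{last}. The mild form then gives $f=\mu$ on $\Gamma$, so that $\bF=\int_{\partial\Omega}\big((U\cdot n)U+n\big)\,dS=0$. This proves property (3).\medskip

\noindent(4) \emph{The conservation laws.} By Lemma \ref{third}, the functions $(|v|+|v|^2)(f+M)$ and $|v|^3f$ are integrable on $\Omega_r\times\R^3$. So for $\psi=v_i$ and $\psi=|v|^2$ we may multiply \eqref{BGK} by $\psi\phi$ and integrate along rays. For $\psi=1$ we start from
\[
\iint f_k\,v\cdot\nabla\phi=\eps_k\int_\Omega(\rho_k-1)\phi\,dx ,
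\]
in which the boundary term is absent because the wall is impermeable. The left-hand side converges to $\iint f\,v\cdot\nabla\phi$. By \eqref{el} and \eqref{basic},
\[
\eps_k\int_{\Omega_r}\rho_k\,dx\le\eps_kK|\Omega_r|+\frac C{\log K}\qquad\text{for every }K\ge2 .
\]
So the right-hand side tends to zero, which proves property (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{free}]
Let $P_1$ and $P_2$ be the reflections in the two planes. The pairs $(g,U)\in\cK$ with $g(P_ix,P_iv)=g(x,v)$ and $P_iU=U$ for $i=1,2$ form a nonempty closed convex set, and $\Phi$ maps this set into itself. We take the fixed points there. The symmetry passes to the limit. Hence $U$ lies in both planes, and the torque is normal to both. So the torque vanishes and $U\in\R\bF$. Since $U\cdot\bF>0$, the multiple is positive.
\end{proof}

\end{document}
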